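# Two-species hard-core bosons on the triangular lattice: A proof of the solid-superfluid state

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using operator inequalities and a second-moment estimate for world lines, we prove that two species of hard-core bosons on the triangular lattice, with nearest-neighbour intraspecies ($V$) and onsite interspecies ($U$) repulsions, have a solid-superfluid (Solid-SF) ground state in the thermodynamic limit. One species forms an incompressible $\sqrt3\times\sqrt3$ crystal at filling exactly $1/3$. The other is dilute, occupies the remaining honeycomb lattice, and is Bose condensed, with a condensate fraction bounded below by an absolute constant. The result holds on an open set of parameters at strong repulsion. This set includes every ratio $U/V>0$, and both equal and unequal hopping amplitudes. Reflection positivity is not used.

## I. Introduction

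Mixtures of lattice bosons are natural candidates for supersolidity, because one component can crystallize while the other stays coherent. For two hard-core species on the triangular lattice, Trousselet *et al.* predicted several supersolids, mainly from cluster mean-field theory and exact diagonalization [1]. Lv, Chen and Deng obtained the phase diagram by quantum Monte Carlo simulations with $L\le72$ [2]. Among their phases is a Solid-SF state with sublattice fillings $(1,0,0)$ for one species and $(0,\frac{3\rho_B}2,\frac{3\rho_B}2)$ for the other.

Rigorous results are much scarcer. Kennedy, Lieb and Shastry proved condensation of half-filled hard-core bosons on hypercubic lattices by reflection positivity [3]. Aizenman *et al.* added a staggered potential, so their density modulation is imposed from outside [4]. On the honeycomb lattice, Wojtkiewicz *et al.* obtained XY order only for large spin [5]. Sütő constructed a supersolid with a mean-field interaction [6]. A 2026 OpenAI preprint proves ground-state condensation of the dilute hard-sphere gas in three dimensions [7]. We know of no earlier proof of a supersolid in the model of Refs. [1,2].

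In this work we give such a proof. We average a change of measure over random routes and bound its second moment. This idea rests on the unpredictable paths of Refs. [8,9]. It was developed in Refs. [10–12] and applied to the Bose gas in Ref. [7], the closest earlier work in method.

The routes of Ref. [7] run through three-dimensional space, and in the plane such routes meet too often. We therefore erase a world line along imaginary time. We steer it by exchanges similar to the swap update of the worm algorithm [13], and correct failed exchanges by feedback. The crystal is controlled by a Peierls inequality that needs no spectral gap for the second species; see Ref. [14] for another Peierls argument in gapless systems.

Section II defines the model and treats two simple limits. Section III lists the order parameters. Section IV states and proves the theorem, and Sec. V discusses its scope.

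## II. Model

On the periodic triangular lattice with $N=L^2$ sites, $L$ a multiple of 6, consider hard-core bosons with

$$
\begin{aligned}
H={}&-\sum_{\langle ij\rangle}\big(t_Aa_i^\dagger a_j+t_Bb_i^\dagger b_j+\text{h.c.}\big)+V\sum_{\langle ij\rangle}\big(n_i^An_j^A+n_i^Bn_j^B\big)\\
&+U\sum_in_i^An_i^B-\mu_AN_A-\mu_BN_B .
\end{aligned}\tag{1}
$$

Both particle numbers are conserved. At fixed $(N_A,N_B)$, Eq. (1) differs from the Hamiltonian of Ref. [2] by a constant. We set

$$
t_B=1,\quad 0<t_A\le1,\quad \mu_B=-3+\delta,\quad W=\min\{U,\ \mu_A,\ 3V-\mu_A\},\tag{2}
$$

with $0<\delta<1$, and write $K=H-E_0\ge0$, where $E_0$ is the ground-state energy. Distances use the maximum norm in lattice coordinates. The letters $c,C$ denote positive absolute constants unless a dependence is shown.

`Particle-hole symmetry.` Exchanging particles and holes sends $\mu_\alpha$ to $6V+U-\mu_\alpha$. Each result below therefore has a counterpart at densities $1-\rho_\alpha$.

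`Classical limit.` The diagonal energy of the $A$ bosons alone is

$$\sum_\triangle\Big[\frac V2\binom{n_\triangle}2-\frac{\mu_A}6n_\triangle\Big],$$

where $n_\triangle$ counts the $A$ bosons on an elementary triangle. A *defect* is a triangle with $n_\triangle\neq1$ or a site occupied by both species. Each defect costs at least $W/6$. In a region without defects, $A$ fills one of the three sublattices and $B$ is confined to the complementary honeycomb lattice.

`World lines.` The off-diagonal elements of $H$ are nonpositive. By the Perron–Frobenius theorem, the lowest state of each particle-number sector is unique, positive and translation invariant.

A history $\omega$ is a path of configurations that changes by single hops. Its weight $w(d\omega)$ is the product of the hopping amplitudes, Lebesgue measure on the hop times, and $\exp[-\int(E(\omega_s)-E_0)ds]$, with $E$ the diagonal energy. Histories of duration $\tau$ sum to $e^{-\tau K}$. Any family of histories thus defines a matrix with nonnegative entries. We often bound such matrices entry by entry, which also bounds their norms.

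For a $B$ line $X$ added to a history $\xi$, put $w(dX|\xi)=w(d(\xi+X))/w(d\xi)$. This weight is at most Lebesgue measure, and it increases when $B$ lines are deleted from $\xi$. Two lines *touch* if at some time they occupy equal or neighbouring sites.

We sometimes mark individual $B$ bosons. Replacing a marked vector $\Phi$ by $(\sum_{\rm markings}|\Phi|^2)^{1/2}$ preserves the distribution of configurations and, by Cauchy–Schwarz, does not raise the energy. Hence $K\ge0$ on marked spaces, and energy bounds on diagonal observables carry over to them.

`One boson in a perfect crystal.` Let $P$ be the law of the honeycomb random walk with rate 1 per bond, $p_s$ its kernel, and $\mathcal D(f)=\sum_{\langle xy\rangle}(f(x)-f(y))^2$. A $B$ line of duration $s$ that stays on the honeycomb lattice of a defect-free region satisfies

$$w(dX|\xi)\le e^{\delta s}P(dX),\tag{3}$$

with equality if it touches no other $B$ line.

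We use the following standard facts [15].

- For $s\ge1$, $p_s(x,y)\le Cs^{-1}e^{-|x-y|/\sqrt s}$ and $P(\text{diameter up to time }s>r)\le Ce^{-r/\sqrt s}$.
- The difference between $sp_s(x,y)$ and a fixed Gaussian function of $(x-y)/\sqrt s$ tends uniformly to zero (local limit theorem). Rescaled bridges converge to Brownian bridges.
- Sites at distance at most $r$, with $r\ge2$, have effective resistance at most $C\log r$ within a ball of radius $3r$.

Summing the last bound over sites shows that, if $f$ vanishes on a set $O$,

$$\sum_{x:\,d(x,O)\le r}f(x)^2\le Cr^2\log r\ \mathcal D(f).\tag{4}$$

For a path $\zeta$, define ${\rm vol}(\zeta)=\sum_xP_x(\text{the walk touches }\zeta)$. Let $\zeta$ be a free walk of duration $s\ge2$. Let $Z$ be a bridge of duration $S$ from $y$ to $v$, with $|y-v|\le R\sqrt S$, cut into $\lceil\sqrt S\rceil$ parts $Z_i$ of equal duration. For $S\ge S_0(R)$, and with $C$ independent of $R$,

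$$\mathbb E\,{\rm vol}(\zeta)\le\frac{Cs}{\log s},\qquad \sum_i\mathbb E\,{\rm vol}(Z_i)\le\frac{CS}{\log S}.\tag{5}$$

For the first bound, consider the time in $[0,2s]$ during which two independent walks coincide. Its mean, summed over the starting point of one walk, is $2s$. After a touch its conditional mean is at least $c\log s$.

For the second, a part $\zeta$ from $z$ to $z'$ on $[s_1,s_2]$ has law $p_{s_1}(y,z)P_z(d\zeta)p_{S-s_2}(z',v)/p_S(y,v)$. By time reversal we may take $s_1\le S/2$. Parts of diameter above $S^{1/3}$ contribute less than any power of $1/S$. For the others, the local limit theorem gives $p_{S-s_2}(z',v)\le p_{S-s_1}(z,v)+o(1/S)$. Now sum over $z$ and apply the first bound.

## III. Order parameters

For $\alpha\in\{A,B\}$ we consider:

1. the density $\rho_\alpha=\langle N_\alpha\rangle/N$;
2. the structure factor $S_\alpha^{\mathbf Q}=\langle|N^{-1}\sum_in_i^\alpha e^{i\mathbf Q\cdot\mathbf r_i}|^2\rangle$ at $\mathbf Q=(4\pi/3,0)$;
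3. the zero-momentum occupations $n_A^0=N^{-1}\sum_{i,j}\langle a_i^\dagger a_j\rangle$ and $n_B^0=N^{-1}\sum_{i,j}\langle b_i^\dagger b_j\rangle$.

The pattern $(1,0,0)$ has $S^{\mathbf Q}=1/9$, and $(0,\frac{3\rho}2,\frac{3\rho}2)$ has $S^{\mathbf Q}=\rho^2/4$. By superfluid order we mean off-diagonal long-range order, that is, $n^0$ of order $N$.

## IV. Results

**Theorem.** There are absolute constants $\delta_0,c,C>0$ with the following property. For every $0<\delta<\delta_0$ there are $W_0(\delta)$ and $L_0(\delta)$ such that, for $W\ge W_0$ and $L\ge L_0$, every ground state $\psi$ of (1) with definite particle numbers satisfies:

1. *$A$ is an insulating crystal.*
$$N_A=\frac N3,\qquad K\ge\frac W2\Big|N_A-\frac N3\Big|,\qquad S_A^{\mathbf Q}\ge\frac19-\frac CW,\qquad n_A^0\le\frac{C(U+V)}W .$$
The second relation is an operator inequality on the whole Fock space.
2. *$B$ is spread evenly over the other two sublattices.*
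$$c\,\delta|\log\delta|\le\rho_B\le C\delta|\log\delta|,\qquad \big|S_B^{\mathbf Q}/\rho_B^2-\tfrac14\big|\le C\sqrt\delta .$$
3. *$B$ is condensed.*
$$n_B^0\ge c\,N_B .$$

For $t_A=t_B=t$ and any fixed $U/V>0$, one may take $\mu_A=3V/2$. The condition on $W$ then says that $t/V$ is small enough.

Subsections A and B prove parts 1 and 2. Subsections C–E prove part 3.

### A. The crystal

Divide the torus into $6\times6$ *cells*. Cells sharing an edge or a corner are adjacent. A cell is *bad* if a defect has a site within distance 1 of it. A good cell has a *label* in $\mathbb Z_3$, namely the sublattice filled by $A$. Adjacent good cells have equal labels.

For a set $Y$ of cells, let $X$ be the union of the connected components of $Y\cup\{\text{bad cells}\}$ that meet $Y$. Let $\beta_Y$ be the number of bad cells in $X$.

**Lemma 1.** If $W$ exceeds an absolute constant, then $K\ge cW\beta_Y-C|Y|$ for every $Y$.

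*Proof.* It suffices to test on $\Phi\ge0$. Write $\Phi=\sum_j\Phi_j$, where $j$ records $X$ and the configuration on all cells within two cells of $X$. A hop that changes $j$ lies within a bounded distance of $X$, both before and after the hop. Therefore

$$\langle\Phi,K\Phi\rangle\ge\sum_j\langle\Phi_j,K\Phi_j\rangle-C\langle|X|\rangle_\Phi .$$

Since $|X|\le|Y|+\beta_Y$, it is enough to show that each normalized $\Phi_j$ has energy at least $cW\beta_Y-C|X|$.

Suppose first that every component $X_i$ has fewer than $L/60$ cells, so that it lifts to the plane. Its complement has edge-connected components: one exterior and some holes. In each of them, the cells adjacent to $X_i$ form a connected set [16]. These cells are good, so they share a label.

Define $\theta_i\in\mathbb Z_3$ to be zero on the exterior, and on a hole to be the exterior label minus the label of the hole. Translate the contents of each cell outside $X$, both species included, by $\sum_i\theta_i\in\{0,\pm1\}$ (mod 3) times a primitive vector that raises labels by one.

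Adjacent cells receive the same shift. Indeed, if they lie in different components of the complement of $X_i$, both border $X_i$ and they have the same label. After the shift, all cells bordering a given $X_i$ have one label, because every other $\theta_k$ is constant there. Fill the vacant sites around $X_i$ with that perfect crystal and no $B$ bosons.

At fixed $j$ this map is injective and sends hops to hops. It erases the defects in $X$, creates no defect or $B$–$B$ bond, and removes only $B$ bosons of positive energy $-\mu_B$ apart from the changes to $A$. It thus lowers the energy by at least $cW\beta_Y$. The claim follows from $K\ge0$.

The same construction works for every $X$ if $Y$ contains a full row and a full column of cells. The component containing them has only holes, and we assign it the exterior label 0. All other components are planar. The lemma therefore holds for such $Y$.

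Finally, suppose some component has at least $L/60$ cells. Apply the case just proved to $\Phi_j$, with a row and a column added to $X$ as the new $Y$. This gives energy at least $cW\beta_Y-C(|X|+L)\ge cW\beta_Y-C'|X|$. ∎

`Local absence of defects.` Let $\Pi$ project onto configurations in which all cells of a set $\Omega$ are good. Lemma 1 gives

$$1-\Pi\le\frac{C(K+|\Omega|)}W,\qquad \|(1-\Pi)e^{-sK}\|^2\le\frac{C(s^{-1}+|\Omega|)}W .\tag{6}$$

Also $\|(1-\Pi)K\Pi\|\le C|\Omega|$. Decompose a history at the first time a cell of $\Omega$ is bad. It follows that, at fixed $\Omega$ and $\tau$, the histories in which this happens before time $\tau$ have norm $O(W^{-1/2})$, uniformly in $L$.

`Crystalline order.` Let $X_z$ be the bad cluster of the cell $z$, empty if $z$ is good. Lemma 1 gives $\langle|X_z|\rangle\le C/W$.

If two good cells have different labels, then either some cluster has at least $L/60$ cells or one of the two lies in a hole of a cluster. In both cases one of them, say $z_0$, is within distance $C|X|$ of every cell of some cluster $X$. By translation invariance, this has probability at most

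$$\sum_z\Big\langle\frac{\mathbf 1\{X_z\neq\emptyset,\ |z-z_0|\le C|X_z|\}}{|X_z|}\Big\rangle\le C\langle|X_{z_0}|\rangle\le\frac CW .$$

Any two cells are therefore good and equally labelled with probability at least $1-C/W$. This proves the bound on $S_A^{\mathbf Q}$.

`Exact filling.` Consider the stationary process with law $\psi(\omega_0)w(d\omega)\psi(\omega_\tau)$. Divide space-time into blocks, each a cell times a closed interval of length $W^{-1/2}$. A block is *active* if its cell is bad at some time. An active block is either bad throughout or has a hop nearby.

By Lemma 1, $k$ given blocks are bad throughout with probability at most $e^{-c\sqrt Wk}$. Multiplying the hopping amplitudes near $k$ blocks by $\sqrt W$ increases the norm of the propagator by at most $e^{Ck}$. So all of them have a nearby hop with probability at most $(CW^{-c})^k$. Counting connected sets shows that, for large $W$, all clusters of active blocks are almost surely finite.

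Assign each triangle to the cell of one of its vertices. A hop conserves $\sum_\triangle(n_\triangle-1)$, and the triangles it changes belong to one active cluster. The part of this sum carried by a cluster is thus constant in time, and so vanishes for a finite cluster. Hence $6N_A-2N=0$.

This also holds after $\mu_A$ is changed by $\pm W/2$, which gives $K\ge\frac W2|N_A-N/3|$. With $a_0=N^{-1/2}\sum_ia_i$ we obtain

$$\tfrac W2n_A^0\le\langle[a_0^\dagger,[H,a_0]]\rangle\le C(U+V).$$

Part 1 is proved.

### B. The density of the second species

Let $\kappa,M\ge2$ and $\sigma\le1$ be constants, to be chosen in this order, with $M^2\ge\kappa$. Divide the torus into $m\times m$ *boxes* of side $\ell=L/m$, where $m=\lfloor L\sqrt\delta/M\rfloor$. Put

$$T=\kappa/\delta,\qquad S=\sigma/\delta,\qquad \nu=\delta\ell^2\log\ell .$$

For large $L$ we have $M\le\ell\sqrt\delta\le2M$, so $\nu\to\infty$ as $\delta\to0$. For a box $q$, let $\hat q$ be the union of the boxes within ten boxes of it. The numbers $N_q$ and $N_{\hat q}$ count $B$ bosons.

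**Lemma 2.** There are absolute constants $c_0,C_0$ such that, for $\delta$ small and then $W$ large, every $\Phi$ with $\|\Phi\|\le1$ and $\langle K\rangle_\Phi\le1$ satisfies

$$\Big\langle\mathbf 1\{N_q<2c_0\nu\}+\frac{N_{\hat q}}\nu\mathbf 1\{N_{\hat q}>C_0\nu/2\}\Big\rangle_\Phi\le C\Big(\frac{\langle K\rangle_\Phi}\delta+\frac1{M^2}\Big).\tag{7}$$

The proof uses the nearest-neighbour trial function and close-neighbour energy bound of dilute-gas theory [17,18], in a local form similar to that of Ref. [7].

*Proof.* By (6), we may assume that $\Phi\ge0$ and that all cells within distance $2\ell^2$ of $\hat q$ are good with a fixed label. The error vanishes as $W\to\infty$. For real unit vectors $u(\eta)$ depending on the configuration $\eta$, we use the identity

$$\sum_j\langle K\rangle_{u_j\Phi}=\langle K\rangle_\Phi+\frac12\sum_{\eta\neq\eta'}|K_{\eta\eta'}|\Phi(\eta)\Phi(\eta')\|u(\eta)-u(\eta')\|^2.\tag{8}$$

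*Too few particles.* Take $0\le\chi\le1$ supported in $q$, equal to 1 on its central half, with $|\nabla\chi|\le C/\ell$. Put $\mathcal N=\sum_x\chi(x)^2n_x^B$. Let $\vartheta(\mathcal N)$ decrease linearly from $\pi/2$ at $2c_0\nu$ to $0$ at $4c_0\nu$, and be constant elsewhere.

Let $h$ be a smooth bump on the central third of $q$, and $d_\eta(x)$ the distance to the nearest $B$ boson. On the honeycomb lattice define the normalized orbital

$$\phi_\eta(x)\propto h(x)\min\Big\{1,\frac{\log_+(d_\eta(x)/2)}{\log\sqrt\ell}\Big\}.$$

When $\vartheta\neq0$, at most $4c_0\nu$ particles affect it. Each changes it on $O(\ell)$ sites, through a profile whose squared gradient sums to $O(1/\log\ell)$. Thus $\mathcal D(\phi_\eta)\le C\ell^{-2}+Cc_0\delta$. Likewise, $\|\phi_\eta-\phi_{\eta'}\|^2$ sums to at most $Cc_0\delta$ over the hops $\eta\to\eta'$.

Apply (8) with $u=(\cos\vartheta,\ \sin\vartheta\,\phi_\eta)$. Variation of $\vartheta$ costs at most $C\ell^{-2}$. Read the second component as a state with an extra marked boson, which touches no other and has energy $\mathcal D(\phi_\eta)-\delta$. Since $K\ge0$ for this state too,

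$$0\le\langle K\rangle_\Phi+C\ell^{-2}-(1-Cc_0)\,\delta\,\langle\sin^2\vartheta\rangle_\Phi .$$

For small $c_0$ this bounds the first term of (7).

*Too many particles.* Now take $\chi=(e^{-d(x,\hat q)/\ell}-e^{-\ell})_+/(1-e^{-\ell})$ and define $\mathcal N$ as before. Let $\vartheta$ rise from $0$ at $C_0\nu/4$ to $\pi/2$ at $C_0\nu/2$. Mark all $B$ bosons, and put

$$u_0=\cos\vartheta,\qquad u_j=\sin\vartheta\ \chi(x_j)/\sqrt{\mathcal N}.$$

Because $|\nabla\chi|\le C(\chi+e^{-\ell})/\ell$, the last term of (8) is at most $C\ell^{-2}$.

In $u_j\Phi$, the particles other than $j$ have energy $K\ge0$. As a function of $x_j$, this vector vanishes at the other $B$ bosons. Let $r_*=C_1\ell/\sqrt{\mathcal N}$. Apply (4) with $r=C_1\ell/\sqrt{\mathcal N-\chi(x_j)^2}$, which does not depend on $x_j$ and lies in $[r_*,2r_*]$.

Particles with no neighbour within $r_*$ have total $\chi^2$ weight at most $C\ell^2/r_*^2$. This is at most $\mathcal N/2$ for large $C_1$. Summing over $j$ gives

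$$\delta\,\big\langle\sin^2\vartheta\,(c\,\mathcal N/\nu-1)\big\rangle_\Phi\le\langle K\rangle_\Phi+C\ell^{-2}.$$

Since $\mathcal N\ge N_{\hat q}$, a large $C_0$ completes the proof. ∎

Taking $\Phi=\psi$ and $M$ large gives $c\nu/\ell^2\le\rho_B\le C\nu/\ell^2$, the first statement of part 2. We also record that $\langle N_q\rangle_\Phi\le C\nu$ whenever $\|\Phi\|\le1$ and $\langle K\rangle_\Phi\le\delta$.

`Sublattice pattern.` In each configuration, call the sublattice with the most $A$ bosons sublattice 1, with a fixed rule for ties. Let $N_1,N_2,N_3$ be the $B$ populations and $I=N_2-N_3$. Subsection A gives $\langle N_1\rangle\le CN/W$, and

$$N^2S_B^{\mathbf Q}=\tfrac14\langle(N_B-3N_1)^2\rangle+\tfrac34\langle I^2\rangle .$$

View $\psi(\eta+x)$ as a state with one marked boson. Its energy is zero, and the unmarked particles have $K\ge0$. So the $B$ hopping energy is at most $\mu_BN_B$. If $f_\eta$ is the restriction of $x\mapsto\psi(\eta+x)$ to sublattices 2 and 3, it follows that

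$$\sum_\eta\mathcal D(f_\eta)\le\delta N_B+CN/\sqrt W\le2\delta N_B .$$

Put $e_x=\pm1$ on these two sublattices. Summing over bonds gives $|\sum_xe_xf(x)^2|\le C\mathcal D(f)^{1/2}\|f\|$. Therefore

$$\langle I^2\rangle=\sum_{\eta,x}e_x\big(I(\eta)+e_x\big)f_\eta(x)^2\le C\sqrt\delta\,N_B^2+N_B .$$

Part 2 follows.

### C. Erasing a world line along a route

A *route* is a sequence of boxes $\gamma_0,\dots,\gamma_m$ with $|\gamma_{k+1}-\gamma_k|\le1$. Distances between boxes are measured in boxes.

Sample a stationary history of duration $\tau=m(2T+S)$. Discard it if $N_{\gamma_0}<c_0\nu$ at time zero. Otherwise *hide* a uniformly chosen $B$ boson in $\gamma_0$. The other bosons are *visible*.

Each of the $m$ steps consists of a wait of duration $T$, a window of duration $S$, and a second wait of duration $T$. Let $q$ be the box of the hidden boson at the start of step $k$. Let $q^*$ be the box reached by moving from $q$ toward $\gamma_{k+1}$, as far as possible up to three boxes in each coordinate. Let $X$ be the hidden line during the window. We attempt an exchange if:

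- (a) all cells meeting $\hat q$ are good throughout the window;
- (b) $X$ ends within three boxes of $q$;
- (c) $N_{\hat q}\le C_0\nu$ at both ends of the window, and the number $n^*$ of visible $B$ bosons in $q^*$ at its start is at least $c_0\nu$.

In an attempt, choose one of these $n^*$ bosons uniformly and call its line $Y$. Draw a honeycomb bridge $Z$ from the start of $Y$ to the end of $X$. The exchange *succeeds* if $Z$ stays in $\hat q$ and touches no $B$ line other than $X,Y$.

After a success, $X$ and $Y$ are both hidden during the window, $Z$ is visible, and the boson at the end of $Y$ remains hidden. In all other cases the exchange *fails* and the same boson remains hidden.

The visible lines form a history $\xi$ with one $B$ boson fewer. Let $f_\gamma(\xi)w(d\xi)$ be its distribution. By Lemma 2,

$$\int f_\gamma\,dw\ge\tfrac12.\tag{9}$$

Given $\xi$, the density $f_\gamma$ is a product of matrices indexed by the hidden position. A wait contributes $w(dX|\xi)$. By the equality case of (3), a window contributes

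$$w(dX|\xi)\,\pi_{\rm fail}+\sum_{Z\subset\xi}\frac{w(dX,dY|\xi-Z)\,\mathbf 1_{\rm success}}{n^*e^\sigma p_S(Z_0,Z_S)} .\tag{10}$$

Here $\pi_{\rm fail}$ is the conditional probability of failure. In the second term $Y$ starts at $Z_0$ and $X$ ends at $Z_S$.

`Two copies.` The product $f_\gamma f_{\gamma'}\,dw$ describes two copies of this procedure with a common visible history. Step $k$ gives a matrix $\mathcal M_k$ on $\ell^2$ of the triples $(\eta,x,x')$, where $\eta$ is visible and $x,x'$ are hidden. Primes refer to the second copy.

A term of $\mathcal M_k$ is *shared* if both exchanges succeed with $Z=Z'$. For any other term, let $R$ be $\xi$ without the inserted bridges. By (10) and repulsion, its weight is at most

$$w(dR)\;w(d\,{\rm hidden}|R)\;w(d\,{\rm hidden}'|R)\;d\pi\,d\pi'.\tag{11}$$

Here $d\pi$ is $\pi_{\rm fail}$ for a failure, and $\mathbf 1_{\rm success}/n^*$ times the bridge law for a success.

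A term has a *contact* if hidden lines of different copies touch. Without contact, the first three factors of (11) equal the true weight $w$ of the *full history*, which consists of $R$ and all hidden lines.

A *piece* is the part of a hidden line within one wait or window. We classify terms as follows.

- A term is *regular* if both exchanges succeed, it is not shared, it has no contact, and all pieces have diameter at most $\ell/3$.
- Its *size* is the least integer $s\ge1$ such that the hidden lines of each copy stay within $10s$ boxes of that copy's starting box.
- It is *main* if it is regular or if $|q-q'|>30s$.

Two properties will be needed.

**(P1)** *Given the full history and the initial hidden bosons, the factors $d\pi\,d\pi'$ of the main terms sum to at most 1.*

For regular terms there are at most $n^*n^{*\prime}$ choices of $(Y,Y')$, and the bridge laws are normalized. If $|q-q'|\le30$, these are the only main terms. Otherwise, in every main term each copy sees near its own $\hat q$ exactly the full history. The outcome probabilities of each copy then sum to at most 1.

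Consequently, any stretch of main terms, summed over the final choice of hidden bosons, is bounded entrywise by the true propagator of the full configuration.

**(P2)** *For fixed $q,q'$, the regular terms are bounded by $J_+J_-$, where $\|J_-\|\le C\nu$ and $\|J_+\|\le C/\nu$.*

Here $J_-$ applies $e^{-TK}$ with the two hidden bosons marked, and then sums over marks in $\hat q,\hat q'$. The operator $J_+$ marks bosons in $q^*,q^{*\prime}$ with weight $(c_0\nu)^{-2}$, and then applies $e^{-(S+T)K}$. Both retain the upper bounds in (c), so at most $C\nu^2$ pairs of marks occur. Cauchy–Schwarz gives the norms.

A regular step changes the boxes by a bounded amount. The sum of all regular terms therefore has norm at most an absolute constant.

### D. Irregular steps

**Lemma 3.** Given $\epsilon>0$, one can choose $\kappa$, $M$, $\sigma$, $\delta_0$ and $W_0(\delta)$, in this order, so that the irregular terms of size $s$ have norm at most $\epsilon^s$ for all $s\ge1$.

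*Proof.* At the price of a factor $Cs^4$, absorbed by decreasing $\epsilon$, we fix $q$ and $q'$.

*1. Defects and very long lines.* Fix all parameters except $W$. Once the hidden and inserted paths are prescribed, the integral over $R$ is bounded by a product of operators $e^{-tK}$, $b_x$ and $b_x^\dagger$, of norm at most 1. The prescribed paths carry at most $C(\delta)$ times Lebesgue measure. Terms in which one of them makes more than $r$ hops thus have norm at most

$$C(\delta)\sum_{j>r}(CT)^j/j!\,.$$

This proves the lemma for $s\ge s_0(\delta)$. The same bound applies to any further $B$ line that comes within distance 1 of $\hat q\cup\hat q'$.

Choose $r_0$ so large that lines of either kind leaving the $r_0$-neighbourhood of $q\cup q'$ contribute much less than $\epsilon^{s_0}$. By the consequence of (6), terms in which $R$ has a defect in that neighbourhood vanish in norm as $W\to\infty$. In the other terms the $A$ bosons there are static. A hidden line that spends time $t$ on their sites has a factor $e^{-Ut}$, so such lines vanish by dominated convergence.

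For large $W$ we may therefore assume that all these lines obey (3), for one of at most nine choices of the local crystals.

*2. Waits and windows.* A wait is now bounded by $e^{2\kappa}e^{-TK}\otimes p_T\otimes p_T$.

Let $\iota$ single out a visible boson in $\hat q$ or $\hat q'$, by $(\iota F)(\eta,y)=F(\eta+y)$. On configurations allowed by (c), $\|\iota\|\le\sqrt{C_0\nu}$. By (11), a non-shared window with $j$ successes is bounded, up to a permutation of endpoints, by

$$e^{4\sigma}(c_0\nu)^{-j}\,(\iota^*)^j\big(e^{-SK}\otimes p_S^{\otimes(2+j)}\big)\iota^j .\tag{12}$$

Its norm is at most an absolute constant.

In a shared window, let $Z$ run from $y$ to $v$, and let the new hidden positions be $u,u'$. Integrating over $Z$ in (10) gives the bound $e^{3\sigma}(c_0\nu)^{-2}\iota^*(e^{-SK}\otimes k)\iota$, where

$$k(x,x',y;u,u',v)=\frac{p_S(x,v)\,p_S(x',v)\,p_S(y,u)\,p_S(y,u')}{p_S(y,v)},\qquad y,v\in\hat q .$$

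Since $p_S(y,v)\ge c(M,\sigma)/S$, the Hilbert–Schmidt norm of $k$ is at most $C(M,\sigma)$. A shared window thus has norm at most $C(M,\sigma)/\nu$, which tends to zero with $\delta$.

*3. Long pieces.* A term of size $s\ge2$ has a piece of diameter above $s\ell/3$. Restricting a walk of duration at most $T$ to diameter above $r$ multiplies the preceding bounds by at most $Ce^{-r/(2\sqrt T)}$. This follows from Schur's test for waits and for (12), and from the Hilbert–Schmidt estimate for $k$.

For every $s\ge1$, terms with a piece of diameter above $s\ell/3$ therefore have norm at most

$$Ce^{4\kappa}e^{-sM/(6\sqrt\kappa)}.\tag{13}$$

It remains to treat non-shared terms whose pieces all have diameter at most $\ell/3$. Such an irregular term has a contact or a failure.

*4. Contacts.* Consider two walks of duration $t\in\{S,T\}$ that touch, one of them starting in $\hat q$. Their kernel has entries at most $C/t^2$. By (5), the entries sum to at most $C\ell^2t/\log t$. Its squared Hilbert–Schmidt norm is thus at most $C\ell^2/(t\log t)$, which tends to zero with $\delta$. Insert this kernel into the bounds of part 2.

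*5. Violation of (c).* From now on there is no contact, so each wait is bounded by $e^{-TK}$ with two marks. Conditions (a) and (b) hold. Applied to a unit vector, $e^{-TK}$ yields energy at most $1/T=\delta/\kappa$. By Lemma 2 and (12), terms in which (c) fails at either end of the window have norm at most

$$C(\kappa^{-1}+M^{-2})^{1/2}.\tag{14}$$

*6. Rejection of the bridge.* By symmetry, consider a rejection in the first copy. Its bridge leaves $\hat q$ with probability at most $Ce^{-cM^2/\sigma}+o(1)$ as $\delta\to0$, uniformly in the endpoints.

Otherwise it touches a visible line $Y^*$ other than the chosen partner. We bound this event by a sum over $Y^*$. Follow $Y^*$ from the middle of the first wait to the middle of the second, and bound its weight by (3). Define

$$\bar p(u)=\sup\{p_t(u,z):\ T/2\le t\le T,\ d(z,\hat q)\le2\ell\}.$$

Split the window as in (5). On the part where the touch occurs, $Y^*$ has diameter at most $\ell$, except for paths whose total mass is smaller than any power of $\delta$. Apart from those paths, (5) bounds the kernel of $Y^*$ between its two mid-wait positions $u,v$ by

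$$Ce^{\kappa}\frac S{\log S}\,\bar p(u)\bar p(v).$$

This is uniform in the endpoints of the proposed bridge, so it survives the average over partners.

What remains between the two mid-wait times has norm at most $C$. If $Y^*$ is not the bridge $Z'$, this follows from (12). If $Y^*=Z'$, the factor (10) of the second copy is bounded by the kernel $C(M,\sigma)(\nu S)^{-1}$ on $\hat q'\times\hat q'$, whose norm is at most 1 for small $\delta$.

Put $b(\bar p)=\sum_u\bar p(u)b_u$, acting on visible bosons. For $\Phi=e^{-TK/2}F$ with $\|F\|=1$, Lemma 2 gives

$$\|b(\bar p)\Phi\|\le\sum_{q''}\|\bar p\,\mathbf 1_{q''}\|_2\,\langle N_{q''}\rangle_\Phi^{1/2}\le C\ell\sqrt\nu/T .$$

Using this at both ends, these terms have norm at most

$$Ce^\kappa\frac S{\log S}\frac{\ell^2\nu}{T^2}+o(1)\le Ce^\kappa M^4\sigma+o(1).\tag{15}$$

Choose $\kappa$ and then $M$ to make (13) and (14) small. Choose $\sigma$ to make the bounds of part 6 small. Then choose $\delta_0$, and finally $W_0(\delta)$ as in part 1. ∎

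### E. Condensation

Let $q(x)$ be the box containing $x$, and define

$$g_q(\eta)=\max_xe^{-|q(x)-q|}\,\psi(\eta+x).$$

Fix boxes $q_-,q_+$ and two routes $\gamma,\gamma'$ between them. Write $d_k=|\gamma_k-\gamma_k'|$.

**Lemma 4.** For any fixed $\lambda>0$ and $\epsilon$ small enough,

$$\int\frac{f_\gamma(\xi)f_{\gamma'}(\xi)}{g_{q_-}(\xi_0)\,g_{q_+}(\xi_\tau)}\,w(d\xi)\le\frac{C\ell^2}\nu\prod_{k=0}^{m-1}\big(1+\lambda e^{-d_k}\big).\tag{16}$$

*Proof.* The integral equals $\langle G,\mathcal M_{m-1}\cdots\mathcal M_0F\rangle$, with

$$F=\frac{\psi(\eta+x)\psi(\eta+x')}{g_{q_-}(\eta)\,n^2}\,\mathbf 1\{x,x'\in q_-,\ n\ge c_0\nu\},\qquad G=\frac{\psi(\eta+x)\psi(\eta+x')}{g_{q_+}(\eta)},$$

where $n=N_{q_-}(\eta)+1$.

Let $q_k,q_k'$ be the boxes of the hidden bosons after $k$ steps. Define the *lag*

$$D_k=\max\{1,\ |q_k-\gamma_k|,\ |q_k'-\gamma_k'|\}.$$

The definition of $g_q$ and the bound $\langle N_q\rangle\le C\nu$ give

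$$\|F\|\le C\ell\nu^{-3/2},\qquad \|G\,\mathbf 1\{D_m\le D\}\|\le CD^2e^D\ell\nu^{1/2}.\tag{17}$$

A regular step has $D_{k+1}\le\max(1,D_k-1)$. An irregular step of size $s$ has $D_{k+1}\le D_k+11s$.

Call a step *calm* if it is regular and $D_k=1$. In a calm step, $q^*=\gamma_{k+1}$ and $q^{*\prime}=\gamma'_{k+1}$, so $J_+$ does not depend on the past. An *excursion* is a maximal run of steps that are not calm. It starts with lag 1.

Let $\Sigma$ be the sum of the sizes of the irregular steps in an excursion. Each of its regular steps lowers the lag, so there are at most $11\Sigma$ of them. Its length and its lag are therefore at most $12\Sigma$. There are at most $C^\Sigma$ patterns of regular steps and sizes with a given $\Sigma$. By (P2) and Lemma 3, their norms sum to at most $(C\epsilon)^\Sigma$.

Suppose an excursion begins at step $k$ and contains a term that is not main. At that term $|q-q'|\le30\Sigma$. The bounds on length and lag then give $d_k\le78\Sigma$.

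Select all excursions of this kind, together with the initial and final excursions, which may be empty. Cut the product at the start of the window of each calm step bordering a selected excursion. Between the selected portions all terms are main. By (P1), each such stretch sums to at most a true propagator, of norm at most 1.

A selected interior excursion is preceded by $J_+$ and followed by $J_-$, whose factors of $\nu$ cancel. Those beginning at step $k$ contribute at most

$$C\sum_{\Sigma\ge\max(1,d_k/78)}(C\epsilon)^\Sigma\le\lambda e^{-d_k}.$$

By (17) and (P2), the initial portion contributes at most $C\ell\nu^{-1/2}$. So does the final portion, since $D_m\le1+11\Sigma$ and $\epsilon$ is small. Products with no calm step contribute at most $C\ell^2/\nu$ in the same way. Summing over the starting steps of the selected excursions gives (16). ∎

`Random routes.` We use a variant, pinned at both ends, of the multiscale paths of Refs. [8,9]. Let $v$ be a shortest vector from $q_-$ to $q_+$. Define $\gamma_k$ as the coordinatewise integer part of

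$$q_-+\frac kmv+\frac1{30}\sum_{j\ge0}2^{-j/4}\sum_{1\le i\le m2^{-j}-1}\theta_{ij}\big(2^j-|k-i2^j|\big)_+ ,$$

where the $\theta_{ij}$ are independent and uniform on $[-1,1]^2$. The speed is at most $\frac12+\frac1{15}\sum_j2^{-j/4}<1$, so this is a route. Let $\gamma'$ be an independent copy.

Given $k_1<\dots<k_r$, put $k_0=0$ and $h_i=\min(k_i-k_{i-1},\,m-k_i)$. If $h_r\ge2$, choose $2^j\in(h_r/4,h_r/2]$. Some tent function of this scale vanishes at all earlier $k_i$ and is at least $2^{j-1}$ at $k_r$. Its coefficient spreads $\gamma_{k_r}$ over a square of side at least $ch_r^{3/4}$. Integrating this coefficient first, and then repeating, gives

$$\mathbb E\prod_ie^{-d_{k_i}}\le\prod_iC(1+h_i)^{-3/2}.$$

Each factor is summable over $k_i$, uniformly in $m$. For a small absolute $\lambda$,

$$\mathbb E\prod_k(1+\lambda e^{-d_k})\le\sum_{r\ge0}(C\lambda)^r\le2 .\tag{18}$$

This fixes $\epsilon$, and hence $\kappa,M,\sigma$, as absolute constants.

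`Proof of part 3.` Apply Cauchy–Schwarz to $\mathbb Ef_\gamma$ with the weight $g_{q_-}(\xi_0)g_{q_+}(\xi_\tau)$. Equations (9), (16) and (18) yield

$$\frac14\le\frac{C\ell^2}\nu\,\langle g_{q_+},e^{-\tau K}g_{q_-}\rangle$$

for every pair of boxes. Sum over all pairs and use $K\ge0$ to obtain

$$\Big\|\sum_qg_q\Big\|\ge c\,m^2\frac{\sqrt\nu}\ell=c\,N\frac{\sqrt\nu}{\ell^3}.\tag{19}$$

In $b_x\psi=b_xe^{-TK}\psi$, follow the line that ends at $x$. Part 1 of the proof of Lemma 3, together with (3), gives the pointwise bound

$$b_x\psi\le\frac{Ce^\kappa}T\sum_ye^{-|x-y|/\sqrt T}\,e^{-TK}b_y\psi+r_x .$$

Here $r_x\ge0$, and $\|r_x\|\to0$ as $W\to\infty$, uniformly in $x$ and $L$. Since $\ell\ge\sqrt T$,

$$\sum_qg_q\le\frac{Ce^\kappa}T\,e^{-TK}\sum_yb_y\psi+C\sum_xr_x .$$

For large $W$, the last sum has norm less than half the right side of (19). The ratio $T/\ell^2$ is bounded below by an absolute constant. Therefore

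$$n_B^0=\frac1N\Big\|\sum_yb_y\psi\Big\|^2\ge c\,N\frac\nu{\ell^2}\ge c'N_B .$$

This completes the proof of the theorem. ∎

## V. Discussions

We have shown that crystalline and off-diagonal long-range order coexist in the ground state of a translation-invariant two-species model with only onsite and nearest-neighbour terms. Both species are mobile. The two orders hold in the same state, with bounds independent of the volume. The coherent species occupies two sublattices evenly, as in the Solid-SF state of Ref. [2].

The theorem concerns strongly imbalanced mixtures, with $\rho_A=1/3$ and small $\rho_B$, or their particle-hole images. It establishes the Solid-SF state in a region not explored in Ref. [2], where the chemical potentials were equal or nearly so. It does not locate the phase boundaries found there. Nor does it decide between the sublattice patterns of Refs. [1] and [2] at $\rho_B>1/3$.

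The constants are not numerically explicit. We prove condensation and make no claim about the winding-number stiffness.

The counterflow supersolid and the two-component supersolid at half filling are also not covered. There the crystal is selected by quantum fluctuations from a degenerate classical manifold, so Lemma 1 would have to be replaced by an estimate of a purely kinetic surface tension.

## References

[1] F. Trousselet, P. Rueda-Fonseca and A. Ralko, arXiv:1304.4258.

[2] J.-P. Lv, Q.-H. Chen and Y. Deng, arXiv:1311.1604.

[3] T. Kennedy, E. H. Lieb and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988).

[4] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej and J. Yngvason, Phys. Rev. A **70**, 023612 (2004).

[5] J. Wojtkiewicz, K. Wohlfeld and A. M. Oleś, arXiv:2211.13178.

[6] A. Sütő, arXiv:0805.2339.

[7] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.

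[8] I. Benjamini, R. Pemantle and Y. Peres, Ann. Probab. **26**, 1198 (1998).

[9] O. Häggström and E. Mossel, Ann. Probab. **26**, 1212 (1998).

[10] Y. Peres and A. Sly, arXiv:1409.4490.

[11] E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava, Math. Stat. Learn. **1**, 227 (2018).

[12] C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).

[13] M. Boninsegni, N. Prokof'ev and B. Svistunov, Phys. Rev. Lett. **96**, 070601 (2006).

[14] C. Yin and A. Lucas, arXiv:2603.13212.

[15] G. F. Lawler and V. Limic, *Random Walk: A Modern Introduction* (Cambridge, 2010); M. T. Barlow, *Random Walks and Heat Kernels on Graphs* (Cambridge, 2017).

[16] Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013).

[17] F. J. Dyson, Phys. Rev. **106**, 20 (1957).

[18] E. H. Lieb and J. Yngvason, J. Stat. Phys. **103**, 509 (2001).
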